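# The André–Oort conjecture for moduli of shtukas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the André–Oort conjecture for moduli of global shtukas with generic legs. The curve, the smooth affine group scheme, the number of legs and the bounds are arbitrary. The degrees of the maximal special subvarieties of a subvariety are bounded polynomially in its degree. We deduce André–Oort, for separable CM points, in arbitrary products of Drinfeld modular varieties.

## 1. Introduction

Breutmann [Bm] proved that moduli stacks of global $\mathbb G$-shtukas are functorial in the curve and in the group. One motivation was an André–Oort conjecture [Bm, Remark 3.28]: the Zariski closure of a set of points coming from tori should be a finite union of special subvarieties. He left the precise formulation open.

The known results of this kind concern Drinfeld modules.

- Breuer treated products of Drinfeld modular curves in odd characteristic [B1, B2], and curves in Drinfeld modular varieties [B3].
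- Hubschmid [Hu] treated a single Drinfeld modular variety, for CM points with separable CM field.
- Binyamini, Novikov and Saettone [BNS1, BNS2] proved an Ax–Schanuel theorem and reproved the case of products of curves by the Pila–Zannier method.

To my knowledge, no such theorem was known for shtukas with several moving legs or for general groups.

### 1.1 Definitions

Let $k=\mathbb F_q$ have characteristic $p$, and put $F=k(t)$. Let $\theta=(\theta_1,\dots,\theta_n)$ be independent variables, put $z_i=t-\theta_i$, and let $\Omega\supset k(\theta)$ be algebraically closed. The general case will reduce to $\mathrm{GL}_r$ over $\mathbb P^1$.

Let $B$ be a $k[\theta]$-scheme on which the $\theta_i-\theta_j$ are invertible for $i\ne j$, and put $\sigma=\mathrm{id}\times\mathrm{Frob}_B$. A *shtuka* over $B$ is a vector bundle $E$ of rank $r$ on $\mathbb P^1\times B$, with an isomorphism $\tau:\sigma^*E\to E$ away from the *legs* $z_i=0$. It has *type* $\mu=(\mu_i)$, where $\mu_i\in\mathbb Z^r$, if locally on $B$ the completion of $E$ along the $i$-th leg has a basis in which $\tau\sigma^*E=z_i^{\mu_i}E$. Let $\mathrm{Sht}_r^\mu$ be the moduli stack.

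For $x\in \mathrm{Sht}_r^\mu(\Omega)$, let $E_x$ be the bundle and $V_x$ its generic fibre. Let $\mathrm{End}(x)$ be the $F$-algebra of $\tau$-equivariant endomorphisms of $V_x$. We call $x$ a *CM point* if $\mathrm{End}(x)$ contains a commutative étale $F$-algebra of degree $r$.

For a power $b\geq1$ of $q$, let $E^{[b]}$ be the direct image of $E$ under $t\mapsto t^b$. Fix $b$ and a CM shtuka $N$ over $\Omega$ with the same legs. Let $\mathbf T(E)$ be a bundle built from $E^{[b]}$ and $N^{[b]}$ by direct sums, tensor products and duals. The associated *Hodge locus* is the $\Omega$-stack of pairs $(E,\mathcal W)$, where $\mathcal W\subset\mathbf T(E)$ is a $\tau$-stable subbundle. It is locally of finite type.

A *special subvariety* is the closure of the image of an irreducible component of a Hodge locus, provided that this image contains a CM point.

### 1.2 Results

**Theorem A.** *An irreducible closed subvariety $X\subset(\mathrm{Sht}_r^\mu)_\Omega$ contains a Zariski dense set of CM points if and only if it is special.*

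*In that case, at every CM point $x$ of a dense open subset of $X$, there is a smooth $\tau$-stable subgroup $H\subset\mathrm{Res}_{\Omega(t)/\Omega(t^b)}\mathrm{GL}(V_x)$, for some $b$, such that the period map identifies the formal germ $\hat X_x$ with the germ of a product of $H$-orbits, one for each leg.*

In §2.3 we cover $\mathrm{Sht}_r^\mu$ by quasi-projective $k$-schemes $S$. For an irreducible $X\subset S_\Omega$ defined over $\overline{k(\theta)}$, let $d(X)$ be the degree of the closure of its image in $S$.

**Theorem B.** *There is a constant $\kappa=\kappa(S)$ with the following property. If $\mathcal Z\subset S$ is a closed $k$-subvariety of degree at most $d$, with $d\ge2$, then $\mathcal Z_\Omega$ contains only finitely many maximal special subvarieties $X$, and each satisfies $d(X)\le d^\kappa$.*

Now let $C/k$ be a smooth projective geometrically connected curve, $\mathbb G$ a smooth affine group scheme over $C$, and $\Omega\supset k(C^n)$. Choose a closed embedding $\mathbb G\subset\mathrm{GL}(\mathcal V)$ and a finite separable map $t:C\to\mathbb P^1$. By [Bm, Theorem 1.3 and §3.2], these give an unramified morphism $\iota$ from $\mathbb G$-shtukas on $C$ to shtukas on $\mathbb P^1$. Call a subvariety of the source *special* if it is the closure of an irreducible component of $\iota^{-1}(X)$, with $X$ special.

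**Corollary C.** *In any bounded moduli stack of $\mathbb G$-shtukas over $\Omega$, with any level structure, every irreducible component of the closure of a set of points coming from tori is special.*

Our notion of special subvariety is broader than Breutmann's tentative one, since it allows non-reductive, twisted and inseparably embedded groups. By Theorem A it is the only possible notion for $\mathrm{Sht}_r^\mu$. In the classical cases it becomes explicit.

**Theorem D.** *Let $Z$ be an irreducible closed subvariety of one of the following spaces over $\Omega$.*

*(a) A product of Drinfeld modular varieties of arbitrary ranks, classifying tuples $(\varphi_j)$ of Drinfeld $A$-modules of generic characteristic. If tuples with separable CM fields are dense in $Z$, then $Z$ is a component of a locus defined by the existence of prescribed endomorphisms of $\bigoplus\varphi_j$.*

*(b) The stack of rank $r$ shtukas on $C$ with $n$ legs of types $\pm(0,\dots,0,1)$. If points with CM by separable fields of degree $r$ are dense in $Z$, then $Z$ is a component of a Hecke translate of the image of a change-of-curve morphism attached to a separable cover $C'\to C$. If $r$ is prime, a proper closed subset of an irreducible component of the stack contains only finitely many such points.*

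Part (a) contains the main theorems of [Hu] and [B1, B2]. We do not treat inseparable CM algebras, which do not come from tori, nor legs in special position.

### 1.3 Method

CM points are the periodic points of canonical Frobenius lifts (§3). A periodic formal germ is algebraic in period coordinates, and a specialization argument shows that it is a Hodge locus (§4).

We then measure a maximal special subvariety $X$ by the least size $h$ of a suitable CM point on it. Bézout's theorem gives $d(X)\le h^{O(1)}$. The Lang–Weil estimate gives a point of a reduction of $X$ over a small finite field, and its canonical lift is a CM point of $X$ of size $O(\log h)$. Hence $h$ is bounded (§5).

Several ideas come from elsewhere. Intersecting with Hecke translates at small split primes is the method of Edixhoven [Ed] and Klingler–Yafaev [KY]. The use of canonical lifts follows Moonen [Mo], and small split primes control CM discriminants in [Ts]. Proposition 8 is an analogue of the bi-algebraicity theorem of [UY]. Its third step is modelled on the criterion of [ABP], and its fifth on Picard–Vessiot theory [MP].

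## 2. Periods and CM points

An *isogeny* is a $\tau$-equivariant isomorphism of generic fibres. We write $\tau^{(l)}=\tau\circ\sigma^*\tau\circ\dots\circ\sigma^{(l-1)*}\tau$.

### 2.1 Transport along Frobenius orbits

Call the points of $\mathbb P^1(\bar k)\subset\mathbb P^1(\Omega)$ *constant*.

**Lemma 1.** *Let $I\subset\mathbb P^1(\Omega)$ be a finite set such that $c\in I\Leftrightarrow c^q\in I$ whenever $c^q$ is not a leg. Then $I$ consists of constant points.*

*Proof.* The orbit $\{c^{q^j}\}_{j\in\mathbb Z}$ of a non-constant point is infinite and contains at most one leg. So membership in $I$ would propagate indefinitely in one direction. ∎

In particular, a $\tau$-equivariant rational map between shtukas over $\Omega$ is regular, with locally free cokernel, at every non-constant point.

### 2.2 The period map

In $V_x\otimes\Omega((z_i))$ we have the lattices $\Lambda_i$ and $\Lambda_i^0$ generated by $E_x$ and $\tau\sigma^*E_x$. Let $D_i$ be the orbit of $\Lambda_i$ under $\mathrm{Aut}(\Lambda_i^0)$. It is a smooth variety. The next lemma is a form of the Serre–Tate theorem for shtukas; compare [AH].

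**Lemma 2.** *Let $E$ be a deformation of $x$ over a local Artin $\Omega$-algebra $R$. There is a unique $\tau$-equivariant rational isomorphism $\Psi:E\dashrightarrow E_x\otimes R$ lifting the identity. It is an isomorphism outside finitely many of the points $\theta_i^{q^l}$, $l\ge0$. The period map $E\mapsto(\Psi(E)\text{ at }\theta_i)_i$ identifies the formal neighbourhood of $x$ with that of $(\Lambda_i)$ in $\prod D_i$, compatibly with isogenies.*

*Proof.* For large $l$, the $q^l$-th power map of $R$ factors through the residue field, so $\sigma^{l*}E=\sigma^{l*}E_x\otimes R$. This forces $\Psi=\tau_x^{(l)}\circ(\tau^{(l)})^{-1}$, and this formula has the stated properties. Since $\sigma^*\Psi$ is an isomorphism at $\theta_i$, we have $\Psi(\tau\sigma^*E)=\Lambda_i^0\otimes R$ there. So the period lies in $D_i(R)$.

Conversely, given deformations $\Lambda_i'\in D_i(R)$, modify $E_x\otimes R$ at each $\theta_i^{q^l}$ by the lattice $\tau_x^{(l)}\sigma^{l*}\Lambda_i'$. The modification is trivial for large $l$, and this construction is inverse to the period map. Compatibility with isogenies follows from the uniqueness of $\Psi$. ∎

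Let $W\subset\mathbf T(E_x)$ be a $\tau$-stable subbundle. We identify such subbundles with their generic fibres. By the same argument, a $\tau$-stable deformation of $W$ is generically $\Psi^{-1}(W\otimes R)$. If this extends to a subbundle at the legs, then transport by $\tau$ extends it everywhere.

Hence the formal neighbourhood of $(x,W)$ in the Hodge locus is the closed formal subscheme of $\prod D_i$ on which $W$ is spanned by a direct summand of $\mathbf T(\Lambda_i')$ for every $i$. We call it a *Hodge germ*.

### 2.3 The schemes $S$

Let $\nu$ bound the absolute values of the entries of $\mu$. Fix integers $e_0$ and $c>n\nu$, and put $\lambda(j)=je_0/r+cj(r-j)$. Consider shtukas of degree $e_0$ whose rank $j$ subbundles all have degree at most $\lambda(j)$, equipped with a $\tau$-equivariant trivialization along a large multiple of $\infty$. They form a quasi-projective $k$-scheme $S$ [Va, Proposition 2.16]. As $e_0$ and $c$ vary, these schemes give an étale cover of $\mathrm{Sht}_r^\mu$. We use the following standard fact.

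$(*)$ *If a shtuka of degree $e_0$ over a field violates the bound $\lambda$, then some $\tau$-stable step of its Harder–Narasimhan filtration violates it.*

Indeed, write $E=\bigoplus\mathcal O(a_j)$ with $a_1\ge\dots\ge a_r$, and choose $j$ maximizing $a_1+\dots+a_j-\lambda(j)$. Then $a_j-a_{j+1}\ge2c>n\nu$. This forces $\tau$ to preserve the sum of the first $j$ summands.

Embed $S$ in $\mathbb P^n\times\mathbb P^M$, with first projection $\theta$, and measure degrees in the Segre embedding. The degree of a reducible variety is the sum of the degrees of its components. All implied constants depend only on $S$.

### 2.4 CM points

Let $K\subset\mathrm{End}(x)$ be a commutative étale $F$-algebra, and let $f:C_K\to\mathbb P^1$ be the corresponding, possibly disconnected, cover. By Lemma 1, $K$ preserves $\Lambda_i$ and $\Lambda_i^0$. So both lattices decompose according to the points $y$ of $C_K$ above $\theta_i$.

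We call $K$ *adapted* if on each $y$-part we have $\Lambda_i^0=z_i^{w_y}\Lambda_i$ for some integer $w_y$. An algebra of degree $r$ is adapted, because its $y$-parts have rank one.

**Lemma 3.** *If $x\in S(\Omega)$ has an adapted algebra, then $x$ is a CM point. Its residue field $k(x)$ is finite and separable over $k(\theta)$, and the constant field of $k(x)$ has degree at most $r!$ over $k$.*

*Proof.* The sheaf $E'=\mathcal O_{C_K}\cdot E_x$ is a vector bundle on $C_{K,\Omega}$. It satisfies $\tau\sigma^*E'=E'(-\Delta)$, where $\Delta=\sum w_y[y]$. Comparing Euler characteristics shows that $\Delta$ has total degree zero over each connected component of the $k$-curve $C_K$.

Choose an effective divisor $\mathfrak n$ on $\mathbb P^1_k$, containing the branch locus of $f$, such that $E'(-\mathfrak n)$ lies in the kernel of the level structure on $E_x$. Its support need only consist of $\infty$, the branch points, and the places where $E'\ne E_x$. Let $J$ be the Picard scheme of line bundles on $C_K$ trivialized along $f^{-1}\mathfrak n$.

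By the degree condition and Lang's theorem, there is $\mathcal L\in J(\Omega)$ with $\sigma^*\mathcal L\cong\mathcal L(-\Delta)$. The shtuka $E'\otimes\mathcal L^{-1}$ has no legs, so it descends to a bundle $N_0$ on $C_K$ over $k$ [Dr, Proposition 1.1]. Thus $V_x$ is a sum of direct images of rank one objects, and $x$ is CM.

The subsheaf $E_x/E'(-\mathfrak n)$ of $E'|_{\mathfrak n}=N_0|_{\mathfrak n}\otimes\Omega$ and the level structure are $\tau$-invariant, hence defined over $k$. So $x$ is obtained from $\mathcal L$ by a construction defined over $k$.

Let $K''/F$ be the splitting field of $K$, with curve $C''$ and constant field $k''$. Choose points $c_i\in C''(\Omega)$ above $\theta_i$ that induce the same embedding of $k''$. Then
$$\Delta=\Delta(c)=\sum_{i,a}w_{i,a}[a(c_i)],$$
where $a$ runs through the maps $C''\to C_K$ over $\mathbb P^1$. Let $U$ be the $n$-th power over $k''$ of $C''\setminus\mathfrak n$. The equation $\sigma^*\mathcal L\cong\mathcal L(-\Delta(c))$ defines a $J(k)$-torsor over $U$. Its connected component $\Sigma$ through $(c,\mathcal L)$ is a finite étale abelian cover of $U$. The construction above works over $\Sigma$, so $k(x)\subset k(\Sigma)$.

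The Frobenius of a closed point of $U$ in $\mathrm{Gal}(\Sigma/U)\subset J(k)$ is, up to sign, the sum of the $\Delta(c)$ over the geometric points $c$ above it. For a place $v$ outside $\mathfrak n$, consider the zero-cycle of all points above $v$ on the diagonal of $U$. Its Frobenius is trivial. Indeed, $\sum_c[a(c)]$ depends only on the component of $C_K$ hit by $a$, and the $w_{i,a}$ belonging to each component sum to zero.

So the degree of the constant field of $\Sigma$ divides the degree $[K'':F]\deg v$ of this cycle. Taking places of two consecutive degrees, we see that it divides $[K'':F]\le r!$. ∎

Thus CM points, with their CM algebras, and Hodge loci are defined over $\overline{k(\theta)}$. Our theorems are therefore independent of $\Omega$. From now on $\Omega$ has the cardinality of the continuum.

## 3. Frobenius lifts

### 3.1 Construction

Put $\mathcal O=\mathbb F_{q^m}[[\varpi]]$ and $L=\mathcal O[1/\varpi]$. A *frame of degree $m$* is a $k$-isomorphism $\Omega\cong\bar L$ under which the $\theta_i$ lie in $\mathcal O$ and their residues $s_i$ have pairwise distinct minimal polynomials $v_i\in k[t]$ of degree $m$. Fix a frame, and fix $\gamma\in\mathrm{Aut}(\Omega/L)$ inducing the $q^m$-th power map on the residue field.

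Let $E$ be a shtuka of type $\mu$ over a $\varpi$-adically complete noetherian $\mathcal O$-algebra $R$. Fix $i$, and write $\zeta=t-s_i$, $z=z_i$ and $\mu_i=(w_1\le\dots\le w_r)$. The completion $M$ of $E$ along $\zeta=0$ is a module over $R[[\zeta]]=R[[z]]$. All factors of $\phi=\tau^{(m)}$ except the first are invertible there. So, locally on $R$, the $\sigma^m$-linear map $\phi$ has matrix $z^{\mu_i}g$ with $g$ invertible.

Call $j$ a *break* if $w_j<w_{j+1}$. For a break $j$, the map $\phi_j=z^{-(w_1+\dots+w_j)}\wedge^j\phi$ is integral and has rank one modulo $z$. A point of the special fibre is *ordinary* if, for all $i$ and all breaks $j$, the square of $\phi_j$ is nonzero at $\zeta=0$. Equivalently, the leading $j\times j$ minors of $g$ are nonzero there. This is an open condition.

Suppose that $E$ has ordinary special fibre. We construct its slope filtration as in [Kz]. Write $g=g_-g_+$, with $g_-$ block lower unipotent and $g_+$ block upper triangular. Changing basis by $g'=z^{\mu_i}g_-z^{-\mu_i}$ replaces $g$ by $g_+\sigma^m(g')$. If $g_-\equiv1$ modulo $(\varpi,\zeta)^l$, then the new $g_-$ is $\equiv1$ modulo $(\varpi,\zeta)^{l+1}$. In the limit we obtain a basis $(e_a)$ in which $g$ is block upper triangular.

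For a break $j$, the span of $e_1,\dots,e_j$ is canonical. Indeed, $\phi_j$ is invertible on its top exterior power and divisible by $z$ on the quotient of $\wedge^jM$ by that line. So the lattice
$$M'=\bigoplus_a R[[\zeta]]\,\zeta^{w_a}e_a$$
is canonical as well. In the displayed basis, $\phi$ has matrix $z^{\mu_i}(\zeta^{-\mu_i}g\zeta^{\mu_i})$, which is of the same form as before.

Define $\Phi E$ by modifying $E$ along $t=s_i^{q^l}$ by the lattice $\tau^{(l)}\sigma^{l*}M'$, for all $i$ and $0\le l<m$. This is a shtuka of type $\mu$. It inherits the level structure, and there is an isogeny
$$\alpha:\Phi E\dashrightarrow E,\qquad\text{with the poles of }\alpha^{\pm1}\text{ bounded by }\nu\textstyle\sum_i[v_i].\tag{1}$$
Modulo $\varpi$ we have $z=\zeta$ and $M'=\phi(\sigma^{m*}M)$. So modulo $\varpi$, the isogeny $\alpha$ is $\tau^{(m)}:\sigma^{m*}E\dashrightarrow E$.

A *chart* is an affine open $\mathrm{Spec}\,\mathcal A\subset S_{\mathcal O}$ with ordinary special fibre. Every finite set of ordinary points lies in a chart. Our construction gives an $\mathcal O$-algebra endomorphism of the completion $\hat{\mathcal A}$ that lifts the $q^m$-Frobenius.

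Thus $\Phi$ acts on the $\Omega$-points with ordinary reduction in $S$, and on their formal neighbourhoods. It commutes with $\gamma$. By Lemma 2, it is given in period coordinates by the isomorphism $\alpha^{-1}$.

Call $x$ *canonical* if $\Phi^lx=x$ for some $l\ge1$. A closed formal subscheme of the germ at such a point is *periodic* if some $\Phi^l$ preserves it. A *branch* of a variety at $x$ is an irreducible component of its formal germ.

### 3.2 Canonical points

**Lemma 4.** *(a) Let $y$ be an ordinary $\mathbb F_{q^{ml}}$-point with a lift $x'\in S(\Omega)$. Then $y$ has a unique canonical lift $\tilde y$. It is fixed by $\Phi^l$, and $\Phi^{lj}x'\to\tilde y$ as $j\to\infty$. Every canonical point $x$ satisfies $\Phi x=\gamma x$.*

*(b) Suppose $\Phi^lx=x$, and let $\pi\in\mathrm{End}(x)^\times$ be the composite of the isogenies (1). At each leg, the lattices $\Lambda_i$ and $\Lambda_i^0$ have a common $\pi$-stable decomposition indexed by integers $w$. On the $w$-part we have $\Lambda_i^0=z_i^w\Lambda_i$, and the eigenvalues of $\pi$ modulo $z_i$ have absolute value $|\theta_i-s_i|^{lw}$.*

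*Proof.* (a) In affine coordinates, $\Phi^l(a)=a^{q^{ml}}+\varpi G(a)$, where $G$ is a tuple of integral restricted power series. So $\Phi^l$ is a strict contraction on the lifts of $y$ over any finite extension of $L$. This gives the first assertions. If $x$ is canonical, then $\Phi x$ and $\gamma x$ are canonical lifts of the same point.

(b) The map $\pi$ preserves the slope filtration of $M[1/\zeta]$. On the graded piece of weight $w$ it is $\zeta^{lw}$ times an automorphism. Its characteristic polynomial there is $\sigma^m$-invariant. So this polynomial has coefficients in $\mathbb F_{q^m}((\zeta))$ and roots of valuation $lw$.

These polynomials are pairwise coprime, so they split the filtration $\phi$-equivariantly. On the $w$-th summand, $\phi$ is $z_i^w$ times an isomorphism. Now extend scalars to $\Omega[[z_i]]$, in which $\zeta=z_i+(\theta_i-s_i)$ is a unit. ∎

After multiplying $l$ by the least power of $p$ that is at least $r$, the minimal polynomial of $\pi$ over $F$ is separable. We then call $\pi$ a *Frobenius element*. By (b), the algebra $F[\pi]$ is adapted. Hence **canonical points are CM points**.

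For the converse, call a frame *good* for $(x,K)$ if every $v_i$ splits completely in $K$ and $\mathcal O_{C_K}$ preserves $E_x$ near $v_i$. By Chebotarev's theorem, any finite set of such pairs has a common good frame.

**Lemma 5.** *Let $K$ be adapted for $x\in S(\Omega)$. In a frame that is good for $(x,K)$, the point $x$ has ordinary reduction in $S$, is canonical, and has a Frobenius element in $K$.*

*Proof.* Goodness passes to subalgebras, so we may assume that $K$ is a minimal adapted algebra. Use the notation of Lemma 3, with $\mathfrak n$ prime to the $v_i$. Since $\Sigma\to U$ is finite étale, $x$ extends to a shtuka over a finite extension of $\mathcal O$.

The module $M$ is the sum of its $y$-parts, and on each of them $\phi$ is $z_i^{w_y}$ times an isomorphism. So the reduction $\bar x$ is ordinary. Moreover, $\Phi$ replaces $\mathcal L$ by $\mathcal L(-\mathfrak d)$, where $\mathfrak d=\sum w_y\mathfrak p_y$ and $\mathfrak p_y$ is the closed point of $C_K$ to which $y$ reduces.

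The divisor $\mathfrak d$ has degree zero on every component, so it has finite order in $J(k)$. Hence $\Phi^lx\cong x$ for suitable $l$, through an element $\pi\in K^\times$ with divisor $l\mathfrak d$. For sufficiently divisible $l$, this $\pi$ acts on $\bar x$ as its Frobenius $\tau^{(ml)}$. The divisor of $\pi$ shows that $F[\pi]$ is adapted. By minimality, $F[\pi]=K$.

It remains to show that $\bar x\in S$. If not, take the subbundle given by $(*)$. It is $\tau$-stable and defined over the field of definition of $\bar x$. So it is stable under $\pi$, hence under $K$. Generically it is therefore $\bar{\mathcal L}\otimes N_0'$, for a subbundle $N_0'\subset N_0$ over $k$.

The intersection of $E_x$ with $f_*(\mathcal L\otimes N_0')$ is a subbundle of the integral family, because near $\mathfrak n$ everything is described by data over $k$. Its two fibres have the same degree. This contradicts $x\in S$. ∎

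**Lemma 6.** *Let $x$ and $N$ be canonical in the same frame, each on its own moduli scheme. Let $W\subset\mathbf T(E_x)$ be $\tau$-stable, with Hodge germ $\mathfrak X$. Then $\Phi\mathfrak X=\gamma\mathfrak X$. In particular $\mathfrak X$ is periodic. If $N=x$, then $W$ is stable under a power of any Frobenius element of $x$.*

*Proof.* Let $\alpha$ act on both $x$ and $N$. By Lemma 4(a), $\alpha(\gamma W)$ is a $\tau$-stable subspace of the same space as $W$.

Give $\Omega(t^b)$ its Gauss valuation. The integral models of $x$ and $N$ define a lattice for this valuation, on which $\tau$ and $\alpha$ are invertible. Since $\alpha$ reduces to $\tau^{(m)}$, the subspaces $\alpha(\gamma W)$ and $W$ have the same reduction. So their distance in the Grassmannian is less than $1$. The map $\tau\sigma^*$ fixes both subspaces and raises distances to the $q$-th power. Hence $\alpha(\gamma W)=W$, which gives $\Phi\mathfrak X=\gamma\mathfrak X$.

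The remaining assertions follow by iteration, since a power of $\gamma$ fixes $(x,N,W)$. ∎

For a subvariety $X\subset S_\Omega$, let $\bar X\subset\mathbb P^M_{\bar k}$ be the reduction of its projective closure. Reduction preserves dimension and does not increase degree.

**Lemma 7.** *Let $X\subset S_\Omega$ be closed and irreducible of dimension $e$, with a periodic branch at a canonical point $x$. In any chart containing $\bar x$, there is a closed subset $\Xi\subset\bar X$ of the special fibre, of dimension $e$, with the following property. For every $y\in\Xi(\bar k)$ we have $\tilde y\in X$, and if $X$ is smooth at $\tilde y$ then $\hat X_{\tilde y}$ is periodic.*

*Proof.* Let $L'/L$ be a finite field of definition for $X$ and $x$. The functions in the affinoid algebra $\hat{\mathcal A}\otimes L'$ that vanish on the branch form a prime ideal. It defines an irreducible analytic subspace $X'\subset X^{\mathrm{an}}$ of pure dimension $e$, with $\Phi^lX'\subset X'$ for some $l$.

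Let $\Xi$ be the special fibre of the flat closure of $X'$. It has dimension $e$, and each of its points $y$ lifts to $X'$. By Lemma 4(a), $\tilde y$ is a limit of points of $X'$, so it lies in $X'$.

If $X$ is smooth at $\tilde y$, then $X'$ and $X$ have the same germ there. A power of $\Phi$ maps this germ into itself and is an automorphism of the ambient germ. So the germ is periodic. ∎

## 4. Periodic germs are Hodge germs

Fix a power $b$ of $q$ that is at least the difference of any two entries of each $\mu_i$. Put $T=t^b$ and $\vartheta_i=\theta_i^b$, so that $z_i^b=T-\vartheta_i$. After scaling lattices by a fixed power of $z_i$, the variety $D_i$ lies in a Grassmannian of $\Lambda_i^0/z_i^b\Lambda_i^0$. This vector space is the fibre of $\sigma^*E_x^{[b]}$ at $\vartheta_i$.

**Proposition 8.** *Let $X\subset S_\Omega$ be irreducible and smooth at a canonical point $x$, and suppose that $\hat X_x$ is periodic.*

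*(a) The germ $\hat X_x$ is a Hodge germ with $N=x$.*

*(b) There is a smooth $\tau$-stable group $H\subset\mathrm{Res}_{\Omega(t)/\Omega(T)}\mathrm{GL}(V_x)$ such that $\hat X_x$ is the germ of $\prod_iH_i\cdot\Lambda_i$. Here $H_i$ is the fibre at $\vartheta_i$ of the closure of $H$ with respect to the lattice $\Lambda_i^0$.*

*Proof.* **Step 1: the germ is an algebraic cone.** Let $\pi$ be a Frobenius element preserving $\hat X_x$. Replace it by its $b$-th power. At the $i$-th leg it is then diagonal, with eigenvalues in $\Omega[[z_i^b]]$, in a basis $(e_a)$ of $\Lambda_i^0$ such that $\Lambda_i=\bigoplus z_i^{-w_a}\Omega[[z_i]]e_a$.

The weights $w_a$ grade $V_x\otimes\Omega((z_i))$ and all tensor constructions on it. By Lemma 4(b), an eigenvalue of $\pi$ determines the degree. So Lemma 6 shows that *every $\tau$-stable subspace of a tensor construction on $x$ is graded at each leg*.

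Let $\mathrm{End}_+$ be the sum of the graded pieces of $\mathrm{End}(V_x)\otimes\Omega((z_i))$ that lower the weight. An open neighbourhood of $\Lambda_i$ in $D_i$ is the affine space $A_i$ of lattices $(1+\xi)\Lambda_i$, where $\xi\in\mathrm{End}_+$ and each entry $\xi_{a'a}$ is a polynomial in $z_i$ of degree less than $w_a-w_{a'}$. Give the coefficients of $\xi_{a'a}$ the positive degree $w_a-w_{a'}$. This makes the coordinate ring of $\prod A_i$ an $\mathbb N^n$-graded ring, on whose monomials $\pi$ acts diagonally.

Two monomials with the same eigenvalue have the same multidegree. Indeed, the ratio of their eigenvalues is a product $\prod\rho_i$, with $\rho_i$ algebraic over $k(\theta_i)$. If the product is $1$, independence of the $\theta_i$ forces $\rho_i\in\bar k$. Then $|\rho_i|=1$, and Lemma 4(b) applies.

It follows that the ideal of $\hat X_x$ is multihomogeneous. So $\hat X_x$ is the germ of an algebraic cone $Y\subset\prod A_i$. The $i$-th projection maps $Y$ into $Y_i=Y\cap A_i$. Let $Y_i^c$ be the schematic closure of $Y_i$ in Plücker space.

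**Step 2: the relations satisfied by $\Psi$.** Put $R=\mathcal O_{X,x}$ and $\mathcal K=\mathrm{Frac}\,R$. Let $u$ be a system of local coordinates, so that $\hat R=\Omega[[u]]$. Let $E$ be the universal shtuka over $R$. For a large integer $\delta$, set
$$\mathcal M=\bigoplus_{j=0}^{\delta}\mathcal Hom(E^{[b]},E_x^{[b]})^{\otimes j}.$$
Write $g^\otimes=(g^{\otimes j})_{j\le\delta}$, and put $\psi=\Psi^\otimes$.

By Horrocks' theorem, $\mathcal M$ is free over $R[T]$. In a basis, $\psi$ is a vector with entries in $\mathcal R[[u]]$, where $\mathcal R$ is obtained from $\Omega[T]$ by inverting the $T-\vartheta_i^{q^l}$ for $l\ge0$. It satisfies $\psi=\tau\,\sigma(\psi)$.

Let $\mathcal W\subset\mathcal M$ be the smallest saturated subsheaf that contains $\psi$ after extension of scalars. Minimality gives $\mathcal W\subset\tau\sigma^*\mathcal W$ generically. The ranks agree, so $\mathcal W$ is $\tau$-stable.

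Consider the first nonzero Fitting ideal $I$ of $\mathcal M/\mathcal W$ at the generic point of the closed fibre. It is generated by $\sigma(I)$, so $I\subset(u)^l$ implies $I\subset(u)^{ql}$. Hence $I$ is the unit ideal. So $\mathcal W$ fails to be a subbundle at only finitely many points of the closed fibre. Since $\sigma$ is flat, Lemma 1 shows that these points are constant.

Let $W$ be the fibre of $\mathcal W$ at the generic point of the closed fibre. By §2.2, $\hat X_x$ is contained in the Hodge germ $\mathfrak X$ of $W$.

**Step 3: no new relations appear at the legs.** We claim that *every $\mathcal K$-linear form that kills the value of $\sigma(\psi)$ at $\vartheta_i$ kills the fibre of $\sigma^*\mathcal W$ there.*

For $j\ge1$ put $c_j=\vartheta_i^{1/q^j}$. Let $W_j$ be the smallest $\mathcal K$-subspace containing $\psi(c_j)$ after extension of scalars. We have
$$\psi(c_j)=\tau(c_j)\,\psi(c_{j+1})^{(q)},$$
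where $\tau(c_j)$ is invertible and $(q)$ raises entries to the $q$-th power. The extension $\mathrm{Frac}\,\hat R/\mathcal K$ is separable, so taking $q$-th powers preserves linear independence over $\mathcal K$. Therefore $W_j=\tau(c_j)W_{j+1}^{(q)}$, and all the $W_j$ have the same dimension $e$.

Use the Weil height $\mathrm{ht}$ on $\mathcal K$ defined by a normal projective model of $X$. The matrices $\tau(c_j)^{\pm1}$ have bounded height, so
$$q\,\mathrm{ht}(W_{j+1})\le\mathrm{ht}(W_j)+\text{const}.$$
Thus the $W_j$ have bounded height. Every effective divisor of bounded degree lies in a hypersurface section of bounded degree. Consequently a single finite-dimensional $\Omega$-space $\mathcal P$, of $e$-vectors with entries in $R$, contains a Plücker vector of every $W_j$.

Expanding in $u$, the equation $\omega\wedge\psi=0$ for $\omega\in\mathcal P\otimes\Omega(T)$ is a linear system in finitely many unknowns with coefficients in $\mathcal R$. It has a nonzero solution at each of the infinitely many values $T=c_j$. So its maximal minors vanish identically, and it has a nonzero solution $\omega$ over $\Omega(T)$.

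The kernel of $v\mapsto\omega\wedge v$ has dimension at most $e$, so $\operatorname{rk}\mathcal W\le e$. On the other hand, $\mathcal W$ is a subbundle at $c_1$, so its fibre there contains $W_1$. The two are therefore equal. Applying $\sigma$ proves the claim.

Take $\delta$ at least as large as the degrees of a set of homogeneous equations $f$ of all the $Y_i^c$. The lattice of $E$ at $\theta_i$ defines a subbundle $\mathrm{Fil}_i$ of $\sigma^*E^{[b]}|_{\vartheta_i}$ over $R$, and the period is $\sigma(\Psi)(\vartheta_i)\cdot\mathrm{Fil}_i$. The expression $f(g\cdot\mathrm{Fil}_i)$ is an $R$-linear form in $g^\otimes$, and by Step 1 it kills $\sigma(\psi)(\vartheta_i)$. Apply the claim and specialize to $x$. For every point $g$ of $\mathrm{Aut}(\Lambda_i^0/z_i^b)$, with values in any $\Omega$-algebra, we obtain
$$g^\otimes\in\sigma^*\mathcal W|_{(x,\vartheta_i)}\quad\Longrightarrow\quad g\Lambda_i\in Y_i^c.\tag{2}$$

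**Step 4: tangent spaces.** Let $\mathrm{End}(V_x)$ act on $\mathcal M_x$ through the first argument of $\mathcal Hom$. This gives a $\tau$-equivariant map of bundles
$$\beta:\mathcal End(E_x)^{[b]}\longrightarrow\mathcal Hom(W,\mathcal M_x/W).$$
Let $\mathfrak s$ be its generic kernel, and put $\mathfrak s_i=\mathfrak s\otimes\Omega((z_i^b))$. Let $\mathfrak t_i$ be the image of $\mathfrak s_i\cap\mathrm{End}(\Lambda_i^0)$ in the tangent space of $D_i$.

We first show that $T\mathfrak X\subset\bigoplus\mathfrak t_i$. At the $i$-th leg, a tangent vector of $\mathfrak X$ has the form $(1+\epsilon\xi)\Lambda_i$, with $\xi\in\mathrm{End}(\Lambda_i^0)$ and $\beta(\xi)$ integral at $\vartheta_i$. By Lemma 1, the image of $\beta$ is saturated at $\vartheta_i$. So there is $\eta\in\mathrm{End}(\Lambda_i)$ with $\xi'=\xi-\eta\in\mathfrak s_i$.

Since $\mathfrak s_i$ is graded, it contains the component $\xi'_+$ of $\xi'$ in $\mathrm{End}_+$. On $\mathrm{End}_+$ we have $\mathrm{End}(\Lambda_i)\subset\mathrm{End}(\Lambda_i^0)$, and on the other graded pieces the reverse inclusion holds. Hence $\xi'_+\in\mathrm{End}(\Lambda_i^0)$ and $\xi-\xi'_+\in\mathrm{End}(\Lambda_i)$. So the tangent vector lies in $\mathfrak t_i$.

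Next, $W$ contains $1^\otimes$. It therefore contains $(1+\epsilon\xi)^\otimes$ for $\xi\in\mathfrak s$. By (2), $\mathfrak t_i\subset TY_i$. Altogether,
$$T\mathfrak X\subset\bigoplus\mathfrak t_i\subset\bigoplus TY_i\subset T_xX\subset T\mathfrak X.\tag{3}$$
The smooth germ $\hat X_x$ is contained in $\mathfrak X$ and has the same tangent space. So $\hat X_x=\mathfrak X$, which proves (a).

**Step 5: the group.** Put $\mathbb K=\Omega(T)$. Let $R'$ be the local ring of $\mathbb P^1_R$ at the generic point of the closed fibre. Its completion is $\mathbb K[[u]]$. Let $P$ be the schematic closure of $\Psi$ in the $R'$-scheme $\mathrm{Isom}(E^{[b]},E_x^{[b]})$.

For $\delta$ large, $P$ is defined by the condition $g^\otimes\in\mathcal W$. Its closed fibre is $H=\{g:g^\otimes\in W\}$. This is $\tau$-stable, and it commutes with $t$ because $\Psi$ does. Since $\Psi$ carries $\mathcal W$ to $W$, we have
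$$P_{\mathbb K[[u]]}=H_{\mathbb K[[u]]}\cdot\Psi.$$
For a point $g$ of $H$ over any $\mathbb K$-algebra, $g\Psi$ lies in $P$. Schematic density gives $gP\subset P$, and so $gH\subset H$. Thus $H$ is a closed submonoid of a linear group, hence a subgroup.

The coordinate ring of $P$ embeds in $\mathbb K[[u]]$, so $P$ is geometrically reduced over $\mathbb K$. Since $R'$ is excellent, the same holds for $P_{\mathbb K[[u]]}$, and hence for $H$. So $H$ is smooth.

By Lemma 1, the closure of $H$ has smooth fibres at all non-constant points. Pulling back by $\sigma$ shows that $H_i$ is smooth. As $\mathfrak s\subset\mathrm{Lie}\,H$, the tangent space of the orbit $H_i\Lambda_i$ contains $\mathfrak t_i$. By (2), this orbit lies in $Y_i^c$. Now (3) shows that its germ is that of $Y_i$, and that $\hat X_x$ is the product of these germs. ∎

**Corollary 9.** *An irreducible closed $X\subset S_\Omega$ is special if and only if, in some frame, it has a periodic branch at a canonical point. In that case $X$ has a dense set of smooth canonical points $x$ such that $\hat X_x$ is a Hodge germ with $N=x$. Moreover, Proposition 8 applies at every CM point of a dense open subset of $X$.*

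*Proof.* Suppose that $X$ has a periodic branch. A proper closed subset of $X$ has reduction of smaller dimension. So the points $\tilde y$ of Lemma 7 at which $X$ is smooth are dense in $X$. At each of them, Proposition 8 gives a Hodge locus whose germ is $\hat X_{\tilde y}$. The image of the corresponding component is dense in $X$, so $X$ is special.

Conversely, let $X$ be special, and let $x$ be any CM point in the image of the defining component. This image contains a dense open subset of $X$. Choose a frame that is good for $x$ and $N$. By Lemmas 5 and 6, the Hodge germ is periodic. So are its finitely many branches, and one of them is a branch of $X$. ∎

In particular, every CM point is itself a special subvariety.

## 5. Bounding maximal special subvarieties

We use three standard effective results.

- **Bézout** ([He]; see also [CM, §2]). We have $\deg(V\cap V')\le\deg V\deg V'$. Cutting $V$ by any number of equations of degree at most $\delta$ gives degree at most $\delta^{\dim V}\deg V$. Linear projection does not increase degree.
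- **Lang–Weil** [CM]. An absolutely irreducible affine variety over $\mathbb F_Q$, of dimension $e>0$ and degree $\delta$, has $Q^e$ points up to an error of at most $\delta^2Q^{e-1/2}+5\delta^{13/3}Q^{e-1}$, provided that $Q>2(e+1)\delta^2$. Any affine variety of dimension $e$ and degree $\delta$ has at most $\delta Q^e$ points over $\mathbb F_Q$.
- **Noether forms** [Ka]. Let $f$ be an absolutely irreducible polynomial of degree $\delta$ over any field. There is an integer polynomial in the coefficients, of degree $\delta^{O(1)}$, that does not vanish at $f$ and whose nonvanishing implies absolute irreducibility.

Fix a finite stratification of $S$ by affine varieties on which the universal bundle is a sum of bundles $\mathcal O(a)$. On each stratum, $\tau$ is given by a fixed matrix. Degrees computed on the strata and in our projective embedding agree up to bounded factors.

**Definition.** Let $X$ be special and let $h\ge2$ be an integer. A *witness of size $h$* for $X$ is a pair $(x,\pi)$ such that:

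1. $x$ is a smooth point of $X$, and $\hat X_x$ is a Hodge germ with $N=x$;
2. $\pi\in\mathrm{End}(x)$ preserves $E_x$ over $\mathbb A^1$, and $F[\pi]$ is étale and adapted;
3. the minimal polynomial $P(t,Y)\in k[t][Y]$ of $\pi$ has degree at most $h$ in $t$.

Suppose that $\Phi^lx=x$ in a frame of degree $m$. Take the corresponding Frobenius element and clear its poles by a power of $\prod v_i$. By (1), the result satisfies conditions 2 and 3 with
$$h=O(ml).\tag{4}$$
So by Corollary 9, every special subvariety has a witness.

If each $P(s_i,Y)$ splits over $\mathbb F_{q^m}$ with distinct roots, then the order $k[t][\pi]$ is maximal and split at each $v_i$. The frame is then good for $(x,F[\pi])$.

**Lemma 10.** *Let $(x,\pi)$ be a witness of size $h$ for $X$, and put $d=d(X)$.*

*(a) There is a good frame for $(x,F[\pi])$ of degree $O(\log h)$.*

*(b) There is such a frame, of degree $m=O(\log hd)$, in which $\bar X$ is absolutely irreducible and defined over $\mathbb F_{q^m}$.*

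*Proof.* We prove (b). Omitting all reference to $X$ proves (a). Call a quantity *small* if it is at most $(hd)^{O(1)}$.

CM points are dense in $X$, so by Lemma 3 it is defined over a finite separable extension of $k(\theta)$. It has at most $d$ conjugates. Let $f_X$ be the Chow form of its closure in $\mathbb P^M$, normalized to have leading coefficient $1$ for a monomial order.

The product of the conjugates of $f_X$, multiplied by a suitable $a(\theta)\in k[\theta]$, is an irreducible polynomial over $k$. This polynomial defines the projection of an incidence variety of degree $O(d)$, so it has degree $O(d)$. By Gauss's lemma, the coefficients of $f_X$ are integral over $k[\theta][1/a]$ and have joint Weil height $O(d)$.

Let $\mathbb M$ be the field generated over $k(\theta)$ by these coefficients and by the roots of all the $P(\theta_i,Y)$. It is separable of degree $O(d)$.

The constant field $k'$ of $\mathbb M$ has bounded degree. To see this, choose a CM point $x'\in X$ that lies on no other conjugate of $X$. Every automorphism fixing $x'$ fixes $X$, so the coefficients of $f_X$ lie in $k(x')$. Lemma 3 bounds the constant field of $k(x')$, and adjoining the roots is an extension of degree at most $(r!)^n$.

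Some linear combination of the generators, with coefficients in $k[\theta]$ of small degree, is a primitive element of $\mathbb M$. It has small height. So its minimal polynomial $G\in k'[\theta,Y]$ is absolutely irreducible, separable in $Y$, and of small degree.

Choose a Noether form that does not vanish at $f_X$. The product of its values at the conjugates of $f_X$ is a nonzero element of $k[\theta][1/a]$, whose numerator $a'$ has small degree.

Take $m$ divisible by $[k':k]$, with $Q=q^m$ of the size of a sufficiently large fixed power of $hd$. The hypersurface $G=0$ has at least $Q^n/2$ points $(s,Y)$ over $\mathbb F_Q$. We discard those at which $\partial G/\partial Y$, $a$, $a'$, or the discriminant of some $P(s_i,Y)$ vanishes. We also discard those at which some $s_i$ lies in a proper subfield, or two of the $s_i$ are conjugate. The number discarded is at most a small multiple of $Q^{n-1/2}$. So some point remains.

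Lift its coordinates $s_i$ to algebraically independent elements $\theta_i\in\mathcal O$. Hensel's lemma gives an embedding $\mathbb M\to L$, which extends to a frame. In this frame each $P(s_i,Y)$ splits with distinct roots. The form $f_X$ has coefficients in $\mathcal O$, and its reduction is absolutely irreducible. That reduction is the Chow form of a cycle with support $\bar X$. ∎

**Lemma 11.** *Let $X$ be a maximal special subvariety of $\mathcal Z_\Omega$ with a witness $(x,\pi)$ of size $h$. Then $d(X)\le(h\deg\mathcal Z)^{O(1)}$.*

*Proof.* Take a frame as in Lemma 10(a), so that $q^m=h^{O(1)}$. By Lemma 5, $x$ is canonical. By Lemma 6, the semilinear automorphism $\Theta=\gamma^{-1}\Phi$ of the germ of $S_\Omega$ at $x$ preserves $\hat X_x$.

For an irreducible $k$-subvariety $\mathcal Y\subset S$ dominating the space of legs, let $\mathcal T(\mathcal Y)$ be the closure of the set of shtukas with generic legs that admit an isogeny, bounded as in (1), to a point of $\mathcal Y$. Each shtuka has only finitely many such neighbours. Indeed, a finite-dimensional space with a bijective Frobenius-linear map has only finitely many stable subspaces. So $\dim\mathcal T(\mathcal Y)\le\dim\mathcal Y$.

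On a pair of strata, such an isogeny $\alpha$ and its inverse $\alpha'$ have $O(m)$ unknown coefficients. The equations $\alpha\alpha'=1$ and $\alpha\tau'=\tau\sigma(\alpha)$ have bounded degree. By Bézout,
$$\deg\mathcal T(\mathcal Y)\le q^{O(m)}\deg\mathcal Y.$$

Start with an irreducible component $\mathcal Y$ of $\mathcal Z$ such that $X\subset\mathcal Y_\Omega$. Let $\mathfrak b$ be a branch of $\mathcal Y_\Omega$ at $x$ that contains $\hat X_x$. Then $\Theta\mathfrak b$ contains $\hat X_x$, and by (1) it lies in $\mathcal T(\mathcal Y)_\Omega$. By dimension, it is a branch of $\mathcal Y'_\Omega$ for some component $\mathcal Y'$ of $\mathcal T(\mathcal Y)$ with $\dim\mathcal Y'=\dim\mathcal Y$.

If $\mathcal Y'\ne\mathcal Y$ for some $\mathfrak b$, replace $\mathcal Y$ by a component of $\mathcal Y\cap\mathcal Y'$ containing the image of $X$. The dimension drops, and the new degree is at most $q^{O(m)}(\deg\mathcal Y)^2$.

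After at most $\dim S$ steps the process stops. At that stage $\deg\mathcal Y\le(h\deg\mathcal Z)^{O(1)}$, and $\Theta$ permutes the branches $\mathfrak b$. A power of $\gamma$ fixes each of these branches, so they are periodic. By Corollary 9, the component of $\mathcal Y_\Omega$ carrying $\mathfrak b$ is special. It contains $X$, so it equals $X$ by maximality. Hence $d(X)=\deg\mathcal Y$. ∎

**Lemma 12.** *If a special subvariety $X$ with $d(X)=d$ has a witness of size $h$, then it has a witness of size $O(\log hd)$.*

*Proof.* Let $(x,\pi)$ be the given witness, and take a frame as in Lemma 10(b). By Lemmas 5 and 6, $x$ is canonical and $\hat X_x$ is periodic. In particular, $\bar X$ meets the ordinary locus of the special fibre of $S$.

On each stratum, the non-ordinary locus is defined by the vanishing of the square of some $\phi_j$. These are equations of degree $q^{O(m)}$. So the points of $\bar X$ that are non-ordinary or outside $S$ lie in a proper closed subset of degree at most $dq^{O(m)}$.

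By a generic projection, the singular locus of $X$ lies in a proper section of $X$ by a hypersurface of degree at most $d$. The reduction of this section is a proper closed subset of $\bar X$ of degree at most $d^2$.

By Lang–Weil, $\bar X$ has a point $y$ outside these two subsets, over a field $\mathbb F_{q^{ml}}$ with $ml=O(m+\log d)$. (If $X$ is a point, take $y=\bar x$ and $l=1$.)

Apply Lemma 7 in a chart containing both $\bar x$ and $y$. Since $\bar X$ is irreducible, $\Xi$ is the whole intersection of $\bar X$ with this chart. So $\tilde y\in X$. It is a smooth point with periodic germ. Proposition 8 and (4) now give a witness at $\tilde y$ of size $O(ml)=O(\log hd)$. ∎

**Proof of Theorem B.** Let $X$ be a maximal special subvariety of $\mathcal Z_\Omega$, and let $h$ be the least size of a witness for $X$. Lemmas 11 and 12 give $h=O(\log h+\log d)$. Hence $h=O(\log d)$, and Lemma 11 gives $d(X)\le d^{O(1)}$. Since $k$ is finite, $S$ has only finitely many closed subvarieties of bounded degree. So there are finitely many $X$. ∎

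**Proof of Theorem A.** We may work on the étale covers $S$. By Corollary 9 and Proposition 8, special subvarieties have dense CM points and are homogeneous as stated.

Conversely, suppose that CM points are dense in $X$. By Lemma 3, $X$ is a component of $\mathcal Z_\Omega$ for a closed $k$-subvariety $\mathcal Z\subset S$. Every CM point of $X$ is special, so it lies in one of the finitely many maximal special subvarieties of $\mathcal Z_\Omega$. One of these contains $X$, and therefore equals $X$. ∎

**Proof of Corollary C.** A torus in $\mathrm{GL}(\mathcal V)$ over $k(C)$ lies in the unit group of a maximal commutative étale subalgebra. Since $t$ is separable, $\iota$ therefore takes points coming from tori to CM points.

Let $Z$ be a component of the closure of a set of such points, and let $\mu$ be the generic type of $\iota(Z)$. By Theorem A, the closure $X$ of $\iota(Z)\cap\mathrm{Sht}_r^\mu$ is special. As $\iota$ is unramified, $\dim\iota^{-1}(X)\le\dim X=\dim Z$. So $Z$ is the closure of a component of $\iota^{-1}(X)$. ∎

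## 6. Proof of Theorem D

**Reduction to Theorem A.** In case (b), take the direct image to $\mathbb P^1$. Its types are again $\pm(0,\dots,0,1)$.

In case (a), choose a separating element $t\in A$. Let $\theta_1$ be its image in $\Omega$, and choose an independent $\theta_2\in\Omega$, enlarging $\Omega$ if necessary. Let $M_j$ be the $t$-motive of $\varphi_j$, of rank $r_j$. Let $M_j^0$ be the motive of $t\mapsto\theta_2+\tau^{r_j}$, which has CM by $\mathbb F_{q^{r_j}}(t)$.

The filtration by $\tau$-degree extends each motive to a periodic chain of bundles on $\mathbb P^1$, which $\tau$ shifts by one step at $\infty$. So the chain-preserving homomorphisms $M_j^0\to M_j$ form a shtuka with legs $\theta_1,\theta_2$ only. Taking the sum over $j$ defines a morphism to some $\mathrm{Sht}_r^\mu$. It takes separable CM points to CM points. It is unramified, because the proof of Lemma 2 shows that a deformation of $M_j$ is determined by its period at $\theta_1$.

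In both cases the closure $X$ of the image of $Z$ is special, and we may take $b=1$. Choose one of the given points $x\in Z$ so that $Z$ and $X$ are smooth there and Proposition 8 applies. Use a frame that is good for its given CM algebra. Then $\hat Z_x=\hat X_x$.

Write $V=\bigoplus V_j$ for the generic fibre of $\bigoplus M_j$ in case (a), and $V=V_1=V_x$ in case (b). Each $V_j$ has rank one over a separable field $K_j\supset F$. The shape of $\Psi$ shows that $H\subset\prod\mathrm{GL}(V_j)$. Put $\mathfrak h=\mathrm{Lie}\,H$.

At each leg, the grading normalizes $H$, because $W$ is graded. Its degrees on $\mathrm{End}(V)$ lie in $\{0,\pm1\}$. The group $H\cap(1+\mathrm{End}_+)$ is smooth with Lie algebra $\mathfrak h_+$ [CGP, Proposition 2.1.8]. It is stable under scaling, so it equals $1+\mathfrak h_+$. Likewise the smooth cone $\hat Z_x$ is the linear space defined by the spaces $\mathfrak h_+$ at the legs.

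**The structure of $\mathfrak h$.** The first leg singles out an embedding $K_j\subset\Omega$. In case (a), factors with the same subfield $K_j\subset\Omega$ are isogenous, and we identify them.

Extend coefficients to a Galois extension $K''/F$ that splits all the $K_j$. Then $V_j=\bigoplus_aL_a$, where $a$ runs through the embeddings $K_j\to K''$ and each $L_a$ has rank one. Above $\theta_1$, the modification divisor of $L_a$ is, up to a common sign, the coset $\Delta_a$ of embeddings $K''\to\Omega$ whose composite with $a$ is the distinguished one.

For $a\ne a'$, the divisor $\Delta_a-\Delta_{a'}$ is nonzero and determines $(K_j,a,a')$. By Lemma 1, the simple objects $\mathrm{Hom}(L_{a'},L_a)$ are therefore nontrivial and pairwise non-isomorphic. So the $\tau$-stable space $\mathfrak h$ is the sum of a diagonal part and of pieces
$$U_{aa'}\otimes\mathrm{Hom}(L_{a'},L_a).$$
Here $U_{aa'}$ is a space of vectors whose coordinates are indexed by the factors with the given CM field. These spaces are permuted by $\mathrm{Gal}(K''/F)$.

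Lie brackets give $U_{aa'}U_{a'a''}\subset U_{aa''}$ for distinct indices, with the coordinatewise product. For each $j$, the relation "$a=a'$, or the $j$-th coordinate of $U_{aa'}$ is nonzero" is thus a preorder. It is invariant under a transitive group action on a finite set, so it is an equivalence relation. In particular, $U_{aa'}$ and $U_{a'a}$ have the same support.

We also claim that $U_{aa'}U_{a'a}U_{aa'}\subset U_{aa'}$. After Galois conjugation, the $(a,a')$-piece lies in $\mathfrak h_+$ at the first leg. Conjugation by $1+\mathfrak h_+$ then shows that $u^2u'\in U_{aa'}$ for $u\in U_{aa'}$ and $u'\in U_{a'a}$. The same holds with $a$ and $a'$ exchanged.

Work over an algebraic closure, and choose $u_0\in U_{aa'}$ of full support. Multiplication by $u_0^2$ embeds $U_{a'a}$ in $U_{aa'}$, and by symmetry this is a bijection. So $U=u_0^{-1}U_{aa'}=u_0U_{a'a}$ contains $1$ and is closed under $(u,u')\mapsto u^2u'$. The squares span $U$: use polarization if $p\ne2$, and injectivity of Frobenius if $p=2$. Hence $U$ is closed under multiplication, which proves the claim.

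**Endomorphisms.** Let $\mathfrak a$ be the associative algebra generated by the off-diagonal part of $\mathfrak h$ and by the product $K$ of the distinct fields $K_j$, acting diagonally. By the two product rules, $\mathfrak a$ and $\mathfrak h$ have the same off-diagonal part. The projection of $\mathfrak a$ to each $\mathrm{End}(V_j)$ is the block algebra of an equivalence relation, so $\mathfrak a$ is semisimple.

The centralizer of $\mathfrak a$ is $\tau$-stable. It lies in the centralizer of $K$, which is spanned by $\tau$-invariant elements. So it is spanned by an $F$-algebra $\mathcal B$ of $\tau$-equivariant endomorphisms of $V$. By the double centralizer theorem, $\mathfrak a$ is the centralizer of $\mathcal B$.

The lattices in $\hat Z_x$ are $\mathcal B$-stable, since $\mathfrak h_+\subset\mathfrak a$. By Lemma 1, forming the centralizer commutes with reduction at the legs. So the locus of $\mathcal B$-stable lattices has tangent space given by $\mathfrak a_+=\mathfrak h_+$. Its germ therefore equals $\hat Z_x$. By the proof of Lemma 2, an endomorphism deforms exactly when it preserves the period lattices. This proves (a).

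In case (b), $\mathcal B$ is a subfield of $K_1$. We may replace it by its compositum with $k(C)$, which preserves all the lattices in $\hat Z_x$. It is then the function field of a separable cover $C'\to C$. The shtuka $\mathcal O_{C'}\cdot E_x$ on $C'$ is isogenous to $x$, and its deformations correspond to the $\mathcal B$-stable lattices. This gives the stated description of $Z$.

Finally, let $r$ be prime. Then $\mathcal B$ is $k(C)$ or $K_1$, so $Z$ is a whole component or a point. The $L_a$ are pairwise non-isomorphic and are permuted transitively, so a point with CM by a field has no proper nonzero $\tau$-stable subbundle. By $(*)$, all such points of a given degree lie in an open substack of finite type. The closure of an infinite set of them in one component therefore has positive dimension, and so it is the whole component. ∎
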